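\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\w{\omega}\def\g{\gamma}\def\wt{\widetilde}
\def\M{\mathcal M}\def\NN{\mathcal N}
\def\Symp{\operatorname{Symp}}\def\Hom{\operatorname{Hom}}

\begin{document}
\title[Symplectic loops and fibered 3--manifolds]{Loops of symplectomorphisms and fibered 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to homotopy equivalence and finite covers, the closed symplectic $4$--manifolds that carry a loop of symplectomorphisms with noncontractible orbits. They are the $S^2$--bundles over the torus and the symplectic circle bundles over fibered $3$--manifolds. No group action and no residual finiteness is assumed. We also show that a closed aspherical manifold of any dimension, with a rational symplectic class and flux group of rank $r$, fibers algebraically over the $r$--torus.
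\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,\w)$ be a closed symplectic manifold. A \emph{symplectic loop} is a smooth path $f_t$, $t\in[0,1]$, of symplectomorphisms with $f_0=f_1=\mathrm{id}$. It has an \emph{orbit class} $\g\in\pi_1(M)$, represented by $t\mapsto f_t(x)$, and a \emph{flux} $a\in H^1(M;\R)$. We call the loop \emph{essential} if $\g\neq1$. A real class on a closed $3$--manifold is \emph{fibered} if it contains a nowhere vanishing closed $1$--form.

Friedl and Vidussi \cite{FV13} proved that a class $\psi$ on a circle bundle $p\colon E\to N$ over a closed $3$--manifold is symplectic if and only if $\psi^2>0$ and $p_*\psi$ is fibered. Bowden \cite{Bow14} extended their classification to circle actions without fixed points. In these results the $3$--manifold is given in advance, and its finite covers detect the fibration.

A loop is a much weaker symmetry than a circle action. It has no orbit space, and nothing is known in advance about the finite covers of $M$. Our main result says that an essential symplectic loop nevertheless produces both the $3$--manifold and its fibration.

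\begin{theorem}\label{thm:main}
Let $(M,\w)$ be a closed symplectic $4$--manifold with an essential symplectic loop of orbit class $\g$ and flux $a$. Then $\g$ has infinite order, and one of the following holds.
\begin{enumerate}
\item $M$ is homotopy equivalent to an $S^2$--bundle over the torus.
\item $M$ is homotopy equivalent to the mapping torus of a diffeomorphism of a closed aspherical Seifert fibered $3$--manifold. Moreover there are a finite cover $M'\to M$, a circle bundle $p\colon E\to N$ over a closed $3$--manifold, and a homotopy equivalence $h\colon E\to M'$ such that
\begin{enumerate}
\item $h$ takes the class of the fiber to $\g$,
\item $h^*a=p^*\phi$ for a fibered class $\phi\in H^1(N;\R)$,
\item $h^*[\w]$ contains an $S^1$--invariant symplectic form.
\end{enumerate}
\end{enumerate}
\end{theorem}

Conversely, the $S^2$--bundles over the torus and the manifolds $E$ above carry symplectic circle actions with noncontractible orbits.

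The proof uses only one dynamical feature of the loop. Call a symplectic isotopy $f_t$, starting at the identity, \emph{displacing} if the end point $\wt f_1$ of its lift to the universal cover has no fixed point. Equivalently, the isotopy has no contractible closed orbit of period one. Essential loops are displacing. We prove two results on such isotopies. The first involves the Bieri--Renz invariants $\Sigma^m$, which are recalled in Section \ref{sec:def}.

\begin{theorem}\label{thm:sigma}
Let $(M,\w)$ be a closed aspherical symplectic manifold of dimension $m$. If $a$ is the flux of a displacing isotopy, then $a$ and $-a$ lie in $\Sigma^m(\pi_1(M);\Z)$.
\end{theorem}

\begin{theorem}\label{thm:l2}
Let $(M,\w)$ be a closed symplectic $4$--manifold and let $a$ be the flux of a displacing isotopy. Let $\pi_1(M)\to G$ be an epimorphism through which $a$ factors. Then all $L^2$--Betti numbers of the corresponding $G$--cover vanish.
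\end{theorem}

Theorem \ref{thm:l2} shows that $M$ is aspherical unless we are in case (1). In the aspherical case Theorem \ref{thm:sigma} exhibits a $3$--dimensional Poincar\'e duality group with nontrivial center in $\pi_1(M)$. A theorem of Bowditch \cite{Bo04} identifies this group.

Section \ref{sec:apps} contains applications to the \emph{flux group} $\Gamma_\w\subset H^1(M;\R)$, which consists of the fluxes of all symplectic loops. One of them holds in every dimension.

\begin{theorem}\label{thm:torus}
Let $(M,\w)$ be a closed aspherical symplectic manifold of dimension $m$ with $[\w]$ rational, and let $r$ be the rank of $\Gamma_\w$. Then there is an extension
\[1\to\nu\to\pi_1(M)\to\Z^r\to1\]
in which $\nu$ is a Poincar\'e duality group of dimension $m-r$ and $H^1(\Z^r;\R)$ is the span of $\Gamma_\w$.
\end{theorem}

The closest earlier results that we know of are the following.
\begin{enumerate}
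\item K\k{e}dra \cite{Ke00} showed that the flux group of an aspherical manifold vanishes if the Euler characteristic is nonzero or the center of the fundamental group is trivial. Further vanishing criteria are due to K\k{e}dra, Kotschick and Morita \cite{KKM06}.
\item L\^e and Ono \cite{LO95} bounded the number of contractible orbits of a symplectic isotopy by the Novikov numbers of its flux; see also \cite{On06}.
\item Damian \cite{Da09} used Floer homology over noncommutative Novikov rings to obtain algebraic fibrations for exact Lagrangians in cotangent bundles. Theorem \ref{thm:sigma} is a counterpart for closed manifolds. Barraud and Gadbled \cite{BG21} studied the Novikov fundamental group for isotopies of small flux.
\end{enumerate}
The moduli spaces in Section \ref{sec:sigma} go back to Gromov \cite{Gr85}. The use of cyclic covers in Section \ref{sec:l2} follows the pattern of L\"uck's proof that mapping tori are $L^2$--acyclic \cite[Theorem~1.39]{Lu02}. The reduction to ends of groups in Section \ref{sec:proof} uses methods of Hillman \cite{Hi02}.

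\begin{remark}
Theorem \ref{thm:main} falls short of a common generalization of \cite{FV13} and the symplectic case. It drops the circle action, but it requires the loop to preserve $\w$, and it determines only the homotopy type. We do not know whether the conclusion holds for loops of diffeomorphisms. Nor do we treat loops with contractible orbits and nonzero flux, which Atallah \cite{At22} has excluded for a large class of manifolds.
\end{remark}

\subsection*{Convention} Manifolds are connected, except for moduli spaces. We write $\pi=\pi_1(M)$ and $S^1=\R/\Z$, and $\wt M$ is the universal cover. Poincar\'e duality groups are of type $FP$, but need not be finitely presented.

\section{Definition of the flux and of the group invariants}\label{sec:def}

\subsection{Symplectic isotopies}
Let $X_t$ generate a symplectic isotopy and put $\theta_t=\iota_{X_t}\w$. The flux is the class $a=\int_0^1[\theta_t]\,dt$. The flux and the map $\wt f_1$ do not change under a homotopy of the isotopy with fixed end points. After such a homotopy we can assume, by \cite[Lemma~2.1]{LO95}, that
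\begin{equation}\label{eq:normal}
\theta_t=\theta+dh_t,\qquad t\in S^1,
\end{equation}
where $\theta$ is a closed form in the class $a$ and $h\colon S^1\times M\to\R$ is smooth.

In the situations that we consider, a Hamiltonian isotopy has a contractible closed orbit \cite{HS95}. Hence a displacing isotopy has $a\ne0$.

\begin{lemma}\label{lem:gap}
For a displacing isotopy there is a $\delta>0$ such that
\[\int_{S^1}|\dot x(t)-X_t(x(t))|^2\,dt\geq\delta\]
for all contractible loops $x$. In particular, vector fields that are $C^0$--close to $X_t$ have no contractible closed orbit of period one.
\end{lemma}

\begin{proof}
Suppose that the integral tends to zero along a sequence of contractible loops. The sequence is bounded in $W^{1,2}$, so a subsequence converges uniformly. The limit is a contractible closed orbit of $X_t$.
\end{proof}

\begin{lemma}\label{lem:loop}
Let $f_t$ be a symplectic loop on a closed $2n$--manifold.
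\begin{enumerate}
\item The orbit class $\g$ is central and acts trivially on $H_*(\wt M)$.
\item For a loop $c$ in $M$, the number $a(c)$ is the area of the torus $(t,s)\mapsto f_t(c(s))$.
\item For $b\in H^1(M;\R)$ we have $b(\g)\int_M\w^n=n\int_M b\wedge a\wedge\w^{n-1}$. In particular $a(\g)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lifts $\wt f_t$ commute with $\pi$ and join the identity to the deck transformation $\g$. This gives (1), and (2) follows from the definition of the flux. For (3), represent $b$ by a closed form. Then $b(\g)=\int_0^1b(X_t)(f_t(x))\,dt$ for every $x$. Integrate against the invariant form $\w^n$, and use $b(X_t)\,\w^n=n\,b\wedge\theta_t\wedge\w^{n-1}$.
\end{proof}

\subsection{The Bieri--Renz invariants}
Let $M$ be a closed triangulated aspherical $m$--manifold. The simplicial chain complex $C_*=C_*(\wt M)$ is a finite free $\Z[\pi]$--resolution of $\Z$. Given a nonzero $a\in H^1(M;\R)$, choose $F\colon\wt M\to\R$ with $F(gx)=F(x)+a(g)$. For a chain $c$ let $v(c)$ be the minimum of $F$ over the vertices in its support, with $v(0)=\infty$.

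We regard $\Sigma^m(\pi;\Z)$ as a cone in $H^1(M;\R)\setminus\{0\}$. Everything we need about it is contained in the following theorem \cite{BR88}.

\begin{theorem}[Bieri--Renz]\label{thm:br}\
\begin{enumerate}
\item The class $a$ lies in $\Sigma^m(\pi;\Z)$ if there is a $\Z[\pi]$--chain map $A\colon C_*\to C_*$ which lifts $\mathrm{id}_\Z$ and satisfies $v(A\sigma)>v(\sigma)$ for all simplices $\sigma$.
\item The set $\Sigma^m(\pi;\Z)$ is open and is contained in $\Sigma^1(\pi;\Z)$.
\item A subgroup $\nu\supset[\pi,\pi]$ is of type $FP_m$ if and only if all nonzero classes vanishing on $\nu$ lie in $\Sigma^m(\pi;\Z)$.
\end{enumerate}
\end{theorem}

A subgroup of $\pi$ has cohomological dimension at most $m$, so for such a subgroup type $FP_m$ implies type $FP$. If $\nu$ is normal of type $FP$ and $\pi/\nu\cong\Z^r$, then $\nu$ is a Poincar\'e duality group of dimension $m-r$ by \cite[Theorem~9.11]{Bi81}.

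\subsection{$L^2$--Betti numbers}
Let $\pi\to G$ be an epimorphism and let $\NN G$ be the group von Neumann algebra. We write
\[b_i^{(2)}(M;G)=\dim_{\NN G}H_i(M;\NN G).\]
The dimension is additive. Passing to the cover given by a subgroup of index $k$ in $G$ multiplies these numbers by $k$, and their alternating sum is $\chi(M)$; see \cite{Lu02}.

The map $H_1(M;\NN G)\to H_1(G;\NN G)$ is onto, so $b_1^{(2)}(M;G)\geq b_1^{(2)}(G)$. A finitely generated group with infinitely many ends has $b_1^{(2)}>0$, by Stallings' splitting theorem and the Mayer--Vietoris sequence. Therefore
\begin{equation}\label{eq:ends}
b_1^{(2)}(M;G)=0\quad\Longrightarrow\quad G\text{ has at most two ends.}
\end{equation}

\section{Symplectic isotopies and algebraic fibrations}\label{sec:sigma}

This section contains the proof of Theorem \ref{thm:sigma}. We assume that $M$ is aspherical and that the isotopy is displacing and satisfies \eqref{eq:normal}. Let $F$ be a primitive of $\theta$ on $\wt M$.

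Fix a compatible almost complex structure $J$ and use the metric $\w(\cdot,J\cdot)$. Choose $\kappa>0$ which bounds $|\theta|$ and $|\theta_t|=|X_t|$. For each $L$ there is a constant $A(L)$ with the following property: any disk in $M$ whose boundary has length at most $L$ has symplectic area at most $A(L)$ in absolute value. Indeed, $\w$ is exact on $\wt M$, and the boundary can be lifted into a compact set depending only on $L$.

For $R\geq1$ let $\beta\colon\R\to[0,1]$ be a smooth function which is $1$ on $[-R,R]$ and has support in $[-R-1,R+1]$. For $\lambda\in[0,1]$ let $\M_\lambda$ be the space of maps $u\colon\R\times S^1\to M$ with
\begin{equation}\label{eq:floer}
\partial_su+J\bigl(\partial_tu-\lambda\beta(s)X_t(u)\bigr)=0,
\qquad\int|\partial_su|^2<\infty .
\end{equation}
Such a map is holomorphic near both ends, so it extends over $S^2$. In particular it has lifts $\wt u$ to $\wt M$, and all loops $u(s,\cdot)$ are contractible. Equation \eqref{eq:floer} gives the pointwise identity
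\begin{equation}\label{eq:energy}
|\partial_su|^2=\w(\partial_su,\partial_tu)+\lambda\beta(s)\,\theta_t(\partial_su).
\end{equation}

The total energy of a solution grows with $R$. The point of the next lemma is that it cannot concentrate anywhere.

\begin{lemma}\label{lem:uniform}
There is a constant $C$, independent of $R$, such that $|du|\leq C$ on $\R\times S^1$ for all $u\in\M_1$.
\end{lemma}

\begin{proof}
Put $e(s)=\int_{S^1}|\partial_su(s,t)|^2dt$ and $A=A(4\kappa)$. Call $s\in\R$ \emph{short} if the loop $u(s,\cdot)$ has length at most $4\kappa$. The short values form a closed set which contains all $s$ with $|s|$ large. Since $|\partial_su|\geq|\partial_tu|-\kappa$, we have $e(s)\geq9\kappa^2$ whenever $s$ is not short.

Let $s_1<s_2$ be short. As $\pi_2(M)=0$, the symplectic area of $u$ on $[s_1,s_2]\times S^1$ is at most $2A$. Integrating \eqref{eq:energy} gives
\[\int_{s_1}^{s_2}e\leq2A+\kappa\int_{s_1}^{s_2}e^{1/2}
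\leq2A+\frac12\int_{s_1}^{s_2}e+\frac{\kappa^2}2(s_2-s_1),\]
and hence
\begin{equation}\label{eq:local}
\int_{s_1}^{s_2}e\leq4A+\kappa^2(s_2-s_1).
\end{equation}

Apply this to the end points of a maximal interval of values that are not short. If $L$ is its length, then $9\kappa^2L\leq4A+\kappa^2L$, so $L\leq A/2\kappa^2$. Thus any interval of length $2$ lies in an interval of length at most $2+A/\kappa^2$ with short end points. By \eqref{eq:local} the energy over it is at most $5A+2\kappa^2$.

This bound is independent of $R$, of $u$ and of the interval. If the derivatives were unbounded, the usual rescaling argument \cite[Section~4.2]{MS12} would produce a nonconstant $J$--holomorphic sphere. There is none, since $\pi_2(M)=0$.
\end{proof}

\begin{lemma}\label{lem:gain}
There is a constant $C'$, independent of $R$, such that
\[F(\wt u(R,0))-F(\wt u(-R,0))\geq2\delta R-C'\qquad\text{for all }u\in\M_1.\]
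\end{lemma}

\begin{proof}
For $|s|\leq R$ we have $|\partial_su|=|\partial_tu-X_t(u)|$, so $e(s)\geq\delta$ by Lemma \ref{lem:gap}. The loops $u(\pm R,\cdot)$ have length at most $C$. Integrating \eqref{eq:energy} over $[-R,R]\times S^1$ yields
\[2\delta R\leq2A(C)+\int_{S^1}\bigl((F+h_t)(\wt u(R,t))-(F+h_t)(\wt u(-R,t))\bigr)dt.\]
The function $h$ is bounded, and $F$ varies by at most $\kappa C$ along each of the two lifted loops.
\end{proof}

\begin{lemma}\label{lem:corr}
For every $B>0$ there are a closed oriented $m$--manifold $\M$, a regular $\pi$--cover $\wt\M\to\M$, and equivariant maps $\wt e_\pm\colon\wt\M\to\wt M$, covering maps $e_\pm\colon\M\to M$ of degree one, such that
\[F\circ\wt e_+-F\circ\wt e_->B.\]
\end{lemma}

\begin{proof}
Fix $R$ with $2\delta R-C'>B$. For $u\in\M_\lambda$ the first term on the right of \eqref{eq:energy} has total integral zero. The Cauchy--Schwarz inequality then bounds the total energy by $\kappa^2(2R+2)$. There are no holomorphic spheres, so $\bigcup_\lambda\{\lambda\}\times\M_\lambda$ is compact.

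The linearization of \eqref{eq:floer} is a real Cauchy--Riemann operator on a trivial bundle over $S^2$. It has index $m$ and a canonical orientation. The space $\M_0$ consists of the constant maps, and these are regular.

Let $\lambda>0$. Then $\partial_su$ does not vanish identically on the band $|s|<R+1$. Otherwise $x=u(s,\cdot)$ would be independent of $s$ and would satisfy $\dot x=\lambda\beta(s)X_t(x)$ for all such $s$. It would then be a constant orbit, which is excluded. Consequently, after a small generic perturbation of $J$ depending on the point of the band, $\M=\M_1$ is a closed oriented manifold, and the union of the $\M_\lambda$ is a compact oriented cobordism from $\M_0=M$ to $\M$. This is the standard transversality argument of \cite[Chapters~3 and~6]{MS12}.

Define $e_\pm(u)=u(\pm R,0)$. These maps extend over the cobordism and are the identity on $\M_0$, so they have degree one. Let $\wt\M$ be the space of lifts $\wt u$ and put $\wt e_\pm(\wt u)=\wt u(\pm R,0)$. The required strict inequality holds before the perturbation by Lemma \ref{lem:gain}. By compactness it survives a sufficiently small perturbation.
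\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
Fix a smooth triangulation of $M$, and let $D$ bound the oscillation of $F$ on each simplex of $\wt M$. Apply Lemma \ref{lem:corr} with $B=2D$. After a small homotopy, $e_-$ is transverse to all simplices. Triangulate $\M$ so that their preimages are subcomplexes.

The preimage of an oriented $j$--simplex is a compact oriented $j$--manifold with corners. Hence $\sigma\mapsto\wt e_-^{-1}(\sigma)$ is an equivariant chain map $C_*(\wt M)\to C_*(\wt\M)$. It preserves the augmentation, because $e_-$ has degree one. Compose it with a subdivision and a simplicial approximation of $\wt e_+$ to obtain $A\colon C_*\to C_*$.

Every simplex in $A\sigma$ is a face of a simplex meeting $\wt e_+(\wt e_-^{-1}(\sigma))$, and $F\geq v(\sigma)-D$ on $\sigma$. Therefore $v(A\sigma)>v(\sigma)+B-2D=v(\sigma)$. Theorem \ref{thm:br}(1) gives $a\in\Sigma^m(\pi;\Z)$. Exchanging $e_+$ and $e_-$ and replacing $F$ by $-F$ gives the same for $-a$.
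\end{proof}

\section{A vanishing theorem for $L^2$--Betti numbers}\label{sec:l2}

When $\w$ does not vanish on $\pi_2(M)$, the proof of Lemma \ref{lem:uniform} breaks down. We use Hamiltonian Floer theory on cyclic covers instead.

\begin{lemma}\label{lem:arnold}
Let $(M,\w)$ be a closed symplectic $4$--manifold with $[\w]$ rational, and let $\pi\to G$ be an epimorphism. Suppose that a Hamiltonian has exactly $q$ contractible orbits of period one, all nondegenerate. Then $b_i^{(2)}(M;G)\leq q$ for all $i$.
\end{lemma}

\begin{proof}
Rescale so that $[\w]$ is integral. Put $\Lambda_0=\C[G][[T]]$ and $\Lambda=\Lambda_0[T^{-1}]$. Let $C_*$ be a Morse complex of the $G$--cover, over $\C[G]$.

All symplectic $4$--manifolds are semipositive, so the construction of Piunikhin, Salamon and Schwarz \cite{PSS96}, \cite[Section~12.1]{MS12} applies. Fix a capping disk and a lift to the $G$--cover for each contractible orbit. Weight each curve by its deck transformation, and by $T$ raised to its area relative to the cappings. (Compare \cite{OP14} for Floer complexes over group rings.) By Gromov compactness only finitely many curves contribute below any given power of $T$. We obtain the Floer complex, whose underlying module is $\Lambda^q$, and chain maps
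\[C_*\otimes\Lambda\xrightarrow{\ \alpha\ }\Lambda^q\xrightarrow{\ \alpha'\ }C_*\otimes\Lambda\]
whose composition is chain homotopic to the identity.

After multiplying by powers of $T$ we have module maps $\alpha,\alpha',P$ defined over $\Lambda_0$, and an $r\geq0$, such that
\[T^r\cdot\mathrm{id}-\alpha'\alpha=\partial P+P\partial.\]
Here $\partial$ is the Morse differential, which does not involve $T$.

For $k>r$ tensor this identity with $\NN G[T]/(T^k)$. The $i$--th homology becomes a sum of $k$ copies of $H_i(M;\NN G)$, and the image of $T^r$ has dimension $(k-r)\,b_i^{(2)}(M;G)$. By the identity, this image is a subquotient of $(\NN G[T]/(T^k))^q$, which has dimension $kq$. Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:l2}]
We assume \eqref{eq:normal}. Lemma \ref{lem:gap} allows small changes of $\w$ and $\theta$. So we may assume that $[\w]$ and $a$ are rational, and that $a$ is nonzero and still factors through $G$.

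Let $c\Z$, with $c>0$, be the image of $a$. Let $M_\infty$ be the corresponding infinite cyclic cover, with primitive $F$ of $\theta$ and generating deck transformation $\tau$, so that $F\circ\tau=F+c$. On $M_\infty$ put
\[H_t^+=F+h_t,\qquad H_t^-=-F-h_{-t}.\]
Their vector fields are $X_t$ and $-X_{-t}$. Neither has a contractible orbit of period one.

Fix a smooth function $\rho\colon\R\to[0,1]$ with $\rho(y)=0$ for $y\leq-1$ and $\rho(y)=1$ for $y\geq1$. For large $k$ define
\[K_t=\rho(F)H_t^++(1-\rho(F))H_t^-\]
on the region $|F|\leq kc/2$, and
\[K_t=kc+(1-\rho(F-kc))(H_t^+-kc)+\rho(F-kc)(H_t^-+kc)\]
on the region $|F-kc|\leq kc/2$. These formulas agree near $F=kc/2$. They also match under $\tau^{2k}$ near $F=-kc/2$ and $F=3kc/2$. So they define a Hamiltonian on the closed manifold $M_{2k}=M_\infty/\langle\tau^{2k}\rangle$.

Outside the bands $|F|\leq1$ and $|F-kc|\leq1$, the vector field of $K_t$ is $X_t$ or $-X_{-t}$. Its length is bounded independently of $k$. Hence every contractible orbit of period one lies within a fixed distance of one of the two bands.

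Up to a deck transformation and an additive constant, the restriction of $K_t$ to a fixed neighborhood of either band does not depend on $k$. We can therefore make all contractible orbits nondegenerate by small perturbations near the bands, chosen once for all large $k$. The number $q$ of these orbits is then independent of $k$.

The cover $M_{2k}$ corresponds to a subgroup $G_{2k}\subset G$ of index $2k$. Lemma \ref{lem:arnold} gives
\[2k\cdot b_i^{(2)}(M;G)=b_i^{(2)}(M_{2k};G_{2k})\leq q\]
for all large $k$. Thus $b_i^{(2)}(M;G)=0$.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

Throughout this section $(M,\w)$ is a closed symplectic $4$--manifold with an essential loop. The lift $\wt f_1$ is the deck transformation $\g$, so the loop is displacing and $a\neq0$. Theorem \ref{thm:l2}, applied to $G=\pi$, gives $\chi(M)=0$. We write $\Pi=\pi_2(M)=H_2(\wt M)$.

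\begin{lemma}\label{lem:oneend}
The group $\pi$ has one end, and $H_j(\wt M)=0$ for $j\geq3$. A nontrivial element of $\pi$ that acts trivially on $\Pi$ has infinite order. In particular $\g$ has infinite order.
\end{lemma}

\begin{proof}
The group $\pi$ is infinite because $a\neq0$, and it has at most two ends by \eqref{eq:ends}. If it had two ends, a finite cover of $M$ would have fundamental group $\Z$ and Euler characteristic zero. That cover would have $b_2=0$, which is impossible for a symplectic manifold.

So $\pi$ has one end. By Poincar\'e duality, $H_3(\wt M)$ and $H_4(\wt M)$ vanish with coefficients in $\Z$ and in $\Z/p$ for every prime $p$. The universal coefficient theorem shows that $\Pi$ is torsion free.

Suppose that a subgroup $P$ of prime order $p$ acts trivially on $\Pi$. The spectral sequence of the cover $\wt M\to\wt M/P$ has only two nonzero rows, and $H_5(\wt M/P)=0$. Hence the differential
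\[\Z/p=H_5(P;\Z)\longrightarrow H_2(P;\Pi)\]
is injective. The target is the $p$--torsion subgroup of $\Pi$, which is zero. This contradiction proves the second assertion, and the last one follows from Lemma \ref{lem:loop}(1).
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Either $M$ is aspherical, or $M$ is homotopy equivalent to an $S^2$--bundle over the torus.
\end{lemma}

\begin{proof}
Put $G=\pi/\langle\g\rangle$. Since $a(\g)=0$, the class $a$ factors through $G$. So $G$ is infinite, and it has one or two ends by Theorem \ref{thm:l2} and \eqref{eq:ends}.

Poincar\'e duality identifies $\Pi$ with $H^2(M;\Z[\pi])$ as an abelian group. There is an exact sequence
\[0\to H^2(\pi;\Z[\pi])\to H^2(M;\Z[\pi])\to\Hom_{\Z[\pi]}(\Pi,\Z[\pi]).\]
The last term vanishes, because $\g$ acts trivially on $\Pi$ and fixes no nonzero element of $\Z[\pi]$. The cohomology of $\langle\g\rangle$ with coefficients in $\Z[\pi]$ is $\Z[G]$, concentrated in degree one. The Lyndon--Hochschild--Serre spectral sequence therefore gives
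\[\Pi\cong H^2(\pi;\Z[\pi])\cong H^1(G;\Z[G]).\]
If $G$ has one end, then $\Pi=0$, and $M$ is aspherical by Lemma \ref{lem:oneend}.

If $G$ has two ends, then $\Pi\cong\Z$ and $\pi$ is virtually $\Z^2$. There are finite covers of arbitrarily large degree with fundamental group $\Z^2$. They have $b_2=2$, so the signature of $M$ is zero. As $b_2^+(M)\geq1$ and $\chi(M)=0$, we get $b_1(M)\geq2$, and hence $b_1(M)=b_2(M)=2$.

Now $H_2(\pi;\Q)$ has dimension at most one. The Hopf sequence shows that $\Pi\otimes_{\Z[\pi]}\Q\neq0$, so $\pi$ acts trivially on $\Pi$. By Lemma \ref{lem:oneend} the group $\pi$ is torsion free, and since $b_1=2$ it is $\Z^2$. Finally, a closed $4$--manifold with fundamental group $\Z^2$ and Euler characteristic zero is homotopy equivalent to an $S^2$--bundle over the torus \cite[Theorem~5.10]{Hi02}.
\end{proof}

We will use the following result \cite{Bo04}.

\begin{theorem}[Bowditch]\label{thm:bowditch}
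A Poincar\'e duality group of dimension three with an infinite cyclic normal subgroup is the fundamental group of a closed aspherical Seifert fibered $3$--manifold.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:oneend} and \ref{lem:dichotomy} it remains to prove (2) when $M$ is aspherical.

Theorem \ref{thm:sigma} gives $\pm a\in\Sigma^4(\pi;\Z)$. The classes that vanish on $\g$ form a rational subspace containing $a$. Since $\Sigma^4$ is open, this subspace contains a rational class $a'$ with $\pm a'\in\Sigma^4(\pi;\Z)$. By Theorem \ref{thm:br} and the paragraph following it, $\nu=\ker(a')$ is a Poincar\'e duality group of dimension three.

The group $\nu$ contains the central element $\g$. By Theorem \ref{thm:bowditch}, $\nu=\pi_1(Y)$ for a closed aspherical Seifert fibered manifold $Y$. Every self homotopy equivalence of $Y$ is homotopic to a diffeomorphism \cite{Wa68,Sc83}. So $\pi=\nu\rtimes\Z$ is the fundamental group of a mapping torus of $Y$. This mapping torus is aspherical, and hence homotopy equivalent to $M$.

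Next we construct $N$ and $E$. A subgroup $\nu_0\subset\nu$ of finite index is the group of an oriented circle bundle over a closed orientable surface of positive genus. Either $\nu_0\cong\Z^3$, or the center of $\nu_0$ is generated by the fiber. In both cases $\nu_0/(\nu_0\cap\langle\g\rangle)$ is a central extension of a surface group by a finite cyclic group. Such an extension splits over a subgroup of finite index.

Thus $\nu/\langle\g\rangle$ contains, with finite index, the group $S$ of a closed orientable surface of positive genus. It has only finitely many subgroups of that index. So a power of the generator of $\Z$ normalizes $S$ and preserves its orientation. By the Dehn--Nielsen theorem, $\pi/\langle\g\rangle$ has a subgroup of finite index $S\rtimes\Z=\pi_1(N)$, where $N$ is a closed orientable surface bundle over the circle.

Let $\pi'\subset\pi$ be the preimage of $\pi_1(N)$, and let $M'$ be the corresponding cover. The central extension
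\[1\to\langle\g\rangle\to\pi'\to\pi_1(N)\to1\]
is realized by an oriented circle bundle $p\colon E\to N$. Both $E$ and $M'$ are aspherical, so there is a homotopy equivalence $h\colon E\to M'$ satisfying (a). We orient $N$ so that $h$ has degree one.

Since $a(\g)=0$, we have $h^*a=p^*\phi$ for some $\phi\in H^1(N;\R)$. Membership in $\Sigma^1$ passes to subgroups of finite index and to quotients, so $\pm\phi\in\Sigma^1(\pi_1(N))$. By \cite[Theorem~E]{BNS87} the class $\phi$ is fibered. This proves (b).

Put $\psi=h^*[\w]$, so that $\psi^2>0$. In an aspherical manifold a map from a torus is determined up to homotopy by its effect on fundamental groups. Hence, for a loop $c$ in $E$, the map $h$ takes the torus obtained by rotating $c$ along the fibers to the torus swept out by $h(c)$ under the lifted symplectic loop. Lemma \ref{lem:loop}(2) gives $p_*\psi=\pm\phi$, which is fibered. By \cite{FV12}, a class of positive square on a circle bundle whose integral along the fiber is fibered contains an invariant symplectic form. This proves (c).
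\end{proof}

\section{Applications to flux groups}\label{sec:apps}

\subsection{Dimension four}

\begin{corollary}\label{cor:flux}
Let $(M,\w)$ be a closed symplectic $4$--manifold. Suppose that $\w$ vanishes on $\pi_2(M)$, or that multiplication by $[\w]$ is injective on $H^1(M;\R)$. Then $\Gamma_\w=0$ unless $M$ is as in Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
It suffices to show that a loop with $\g=1$ has zero flux. In the first case the tori of Lemma \ref{lem:loop}(2) are homologous to spheres, so $a=0$. In the second case Lemma \ref{lem:loop}(3) gives $a\wedge\w=0$, and again $a=0$.
\end{proof}

\begin{corollary}
Let $(M,\w)$ be a closed aspherical symplectic $4$--manifold. If the identity component of $\Symp(M,\w)$ has a nontrivial element of finite order, then $M$ is as in Theorem \ref{thm:main}(2).
\end{corollary}

\begin{proof}
Join the identity to an element $f$ of order $k>1$ by an isotopy of flux $a$. The Hamiltonian group is torsion free when $\pi_2(M)=0$, by Polterovich \cite{Po02}, so $a\neq0$. The $k$--th power of the isotopy is a loop of flux $ka$. Now apply Corollary \ref{cor:flux}.
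\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}

Since $[\w]$ is rational, Lemma \ref{lem:loop}(2) shows that $\Gamma_\w$ is a lattice in a rational subspace $V\subset H^1(M;\R)$ of dimension $r$.

A loop with trivial orbit class has zero flux, because $\pi_2(M)=0$. A loop with zero flux is not displacing, so its orbit class is trivial. We therefore have a well defined injective homomorphism $a_0\mapsto\g(a_0)$ from $\Gamma_\w$ to the center of $\pi$.

Choose closed forms representing the classes in $V$, depending linearly on the class. Choose also a bounded fundamental domain for $\Gamma_\w$ in $V$. There is a constant $L$ such that, for $b$ in this domain, the lifted time one map $\wt g_b$ of the corresponding symplectic flow moves all points of $\wt M$ by at most $L$.

Only finitely many central elements of $\pi$ move some point by at most $L$. Indeed, the displacement function of a central element is $\pi$--invariant, so the point can be taken in a fixed compact set.

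Now let $a\in V$ be nonzero. For large $k$ write $ka=a_0+b$, with $a_0\in\Gamma_\w$ and $b$ in the fundamental domain. Compose a loop of flux $a_0$ with the flow of $b$. The result is an isotopy of flux $ka$ whose lifted end point is $\g(a_0)\circ\wt g_b$. As $k\to\infty$ the element $\g(a_0)$ leaves every finite set, so the isotopy is eventually displacing.

By Theorem \ref{thm:sigma}, every nonzero class in $V$ lies in $\Sigma^m(\pi;\Z)$. Let $\nu$ be the common kernel of these classes. Then $\pi/\nu\cong\Z^r$. By Theorem \ref{thm:br}(3) and the paragraph following it, $\nu$ is a Poincar\'e duality group of dimension $m-r$. \qed

\end{document}
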